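\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,parskip}
\newcommand\R{\mathbb{R}}
\newcommand\Hh{\mathcal{H}}
\newcommand\eps{\varepsilon}
\newcommand\be{\mathbf{e}}
\newcommand\bd{\mathbf{d}}
\newcommand\bH{\mathbf{H}}
\newcommand\bm{\mathbf{m}}
\newcommand\bB{\mathbf{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\FF{\mathfrak{F}}
\DeclareMathOperator\spt{spt}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dv{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand\thethmx{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remarkx}{Remark}
\renewcommand\theremarkx{\Alph{remarkx}}
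\numberwithin{equation}{section}

\begin{document}

\title[Two-Dimensional Brakke Flows with Multiplicity]{On the Almost Everywhere Regularity of Two-Dimensional Brakke Flows with Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional integral Brakke flows in $\R^n$. Brakke's regularity theorem shows that such a flow is smooth almost everywhere if its multiplicity is $1$ almost everywhere. We show that, for time slices, this hypothesis is unnecessary. In any codimension, almost every time slice is a smooth surface of locally constant multiplicity outside a closed set of zero area.

The proof is by unique continuation. It uses a two-point version of the energy non-concentration estimate of Becker-Kahn, Minter and Wickramasekera, a one-sided comparison of mass excess with tilt excess for varifolds with square integrable mean curvature, and a Carleman estimate derived from Brakke's inequality.
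\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

Let $(\mu_t)$ be an integral Brakke flow in an open subset of $\R^n$. Brakke's regularity theorem \cite{Bra78}, of which complete proofs are given in \cite{KT14,Ton14}, says that the flow is smooth wherever it is close to a plane of multiplicity $1$. Consequently, under the \emph{unit density hypothesis} that the multiplicity is $1$ almost everywhere, almost every time slice is smooth almost everywhere. Whether this conclusion survives without the hypothesis has been open since \cite{Bra78}. The question matters because multiplicity can appear in weak limits, and general results such as \cite{KT17,Ton03} assert only that it is an integer.

Catenoids show that there is no $\eps$-regularity theorem near a plane of multiplicity $Q\geq 2$. For general integral flows it is known that almost every slice is $C^2$-rectifiable \cite{Men13}, and that at almost every point the tangent flow is a unique static plane \cite{LW26}. Neither result gives a neighbourhood in which a slice is smooth. More is known in special classes, such as the flows of curves constructed by Kim and Tonegawa \cite{KT20} and the outermost flows of smooth closed embedded surfaces in $\R^3$ \cite{BK23}. The static case, that of stationary integral varifolds, was settled only recently by OpenAI \cite{OAI26a,OAI26b}, following work of Brena, De Lellis and Franceschini \cite{BDF25}.

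Our main result answers the question for surfaces, in every codimension and for every multiplicity.

\begin{thmx}\label{thm:A}
Let $(\mu_t)$ be a two-dimensional integral Brakke flow in an open subset of $\R^n$. Then for almost every $t$ there is a relatively closed set $\cS_t\subset\spt\mu_t$ with $\Hh^2(\cS_t)=0$ such that, near each point of $\spt\mu_t\setminus\cS_t$, the measure $\mu_t$ is a constant integer multiple of the area measure of a smooth embedded surface.
\end{thmx}

In particular, Theorem \ref{thm:A} applies unconditionally to the flows of grain boundaries \cite{KT17} and to limits of the Allen--Cahn equation \cite{Ton03} in $\R^3$. It follows from a pointwise criterion. Write $\bm=\mu_t\,dt$ and let $\theta$ denote the multiplicity.

\begin{thmx}\label{thm:B}
Let $(\mu_t)$ be as in Theorem \ref{thm:A}. Suppose that for a point $(X_0,t_0)$ and an integer $Q\geq1$:
\begin{enumerate}
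\item[(i)] the parabolic blow-ups of the flow at $(X_0,t_0)$ converge, at every time in $\R$, to one static plane of multiplicity $Q$;
\item[(ii)] $\bm\big(\{\theta\neq Q\}\cap(\bB_r(X_0)\times(t_0-r^2,t_0+r^2))\big)=o(r^4)$ as $r\to0$.
\end{enumerate}
Then near $X_0$ the measure $\mu_{t_0}$ is $Q$ times the area measure of a smooth embedded surface.
\end{thmx}

\subsection{Remarks}

\begin{remarkx}[Higher Dimensions]
We do not settle the problem for flows of dimension at least $3$. Part \ref{part:slice} uses that $\int|H|^2$ is scale invariant for surfaces, and that a two-dimensional neck has logarithmically large capacity.
\end{remarkx}

\begin{remarkx}[Time Slices]
The evolution is essential, since a surface with bounded mean curvature can have a singular set of positive area \cite[6.1]{Bra78}. Exceptional times must be allowed, since at a time when the multiplicity of a plane drops the slice can be any intermediate measure. We claim no smoothness on a space-time neighbourhood. Already for the heat equation, infinite order vanishing at a point forces vanishing only on that time slice.
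\end{remarkx}

\subsection{Overview of the Proof}

At a point as in Theorem \ref{thm:B}, smooth flows approximate $(\mu_t)$ to infinite order, and we want a unique continuation theorem. Brakke's inequality controls mass, whereas a Carleman estimate needs Dirichlet energy. We must therefore show that the mass excess is at most half the tilt excess, up to an error much smaller than the square of the height $\eta$. The difference is a signed measure $\sigma$, which lives mainly on the necks joining the sheets.

Our starting point is the energy non-concentration estimate of Becker-Kahn, Minter and Wickramasekera \cite[property $(\mathfrak{B}6)$]{BMW25}. They test the first variation with a truncation of the height above the average of the sheets. In effect, they find that a layer of thickness $\alpha$ carries energy $O(\alpha\eta)$. We use a two-point form of this test, in which height is measured from all the sheets at once. It shows that necks much smaller than $\eta$ carry a negligible part of $\sigma$. For the other necks we use the sign. If their contribution were positive, a logarithmic potential of $\sigma$ would attain its minimum at such a neck, and about that point the height would grow beyond $\eta$. This is Part \ref{part:slice}.

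The signed comparison, and the use of a potential to select a centre where its cumulative integral is non-negative, appear first in \cite[Theorem 3.1]{OAI26a}. That theorem is proved for stationary varifolds of any dimension, by induction on the multiplicity. It does not apply to the slices of a flow, and we use no result from that paper.

In Part \ref{part:local} we fit smooth flows to $(\mu_t)$ with quadratic error, as is done for minimal graphs in \cite{BDF25,OAI26a}. In Part \ref{part:uc} we glue the fits into a centre manifold, in the manner of \cite{Alm00,DS16}, and prove a Carleman estimate with a convexified Gaussian weight, as in the linear theory \cite{Poo96,EF03}. The signed estimate gains only powers of $|\log\eta|$, so we apply the Carleman estimate repeatedly with increasing parameters.

\section{Notation and Preliminaries}

Points of $\R^n=\R^2\times\R^{n-2}$ are $X=(x,z)$, and $\pi(X)=x$. We write $\bB_r(X)$ for ambient balls, $B_r(x)$ for discs, and
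\[
C_r(x)=B_r(x)\times\R^{n-2},\qquad P_r(x,t)=B_r(x)\times(t-r^2,t+r^2).
\]
The centre is omitted when it is $0$. If $P=P_r(x,t)$ then $\lambda P=P_{\lambda r}(x,t)$. Planes are identified with orthogonal projections. The tangent plane of a varifold is $S$, and $\nabla^S$ is the tangential gradient.

An estimate holds \emph{in the interior} if it holds over each fixed smaller concentric disc or cylinder, with any integral on its right side taken over a larger one. Only finitely many such margins occur. Constants may depend on them and on $n$, $Q$ and the bound $\Lambda$ below. Test functions are compactly supported in $x$, and are tacitly cut off in $z$ away from the surfaces involved.

\subsection{Brakke Flows}
A two-dimensional integral Brakke flow is a family of Radon measures $\mu_t$, with $t$ in an open interval, having the following properties. For a.e.\ $t$, $\mu_t$ is the weight of an integral $2$-varifold $V_t$ with generalised mean curvature $H$. We have $H\in L^2_{\rm loc}(\bm)$. For all $t_1<t_2$ and all non-negative $\Phi\in C^1_c$,
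\begin{equation}\label{E:brakke}
\mu_{t_2}(\Phi)-\mu_{t_1}(\Phi)\leq\int_{t_1}^{t_2}\!\!\int\big(\partial_t\Phi+\nabla\Phi\cdot H-\Phi|H|^2\big)\,d\mu_t\,dt .
\end{equation}
Thus $\int\Phi\,d\cD:=\int(\partial_t\Phi+\nabla\Phi\cdot H-\Phi|H|^2)\,d\bm$ defines a Radon measure $\cD\geq0$. We use these known facts.
\begin{itemize}
\item $H\perp S$ almost everywhere \cite[5.8]{Bra78}.
\item By Huisken's monotonicity formula \cite{Hui90,Ilm95,Eck04}, locally $\mu_t(\bB_r(X))\leq\Lambda r^2$. Also, if $X_0\in\spt\mu_{t_0}$, if $\varrho$ is the two-dimensional backward heat kernel centred at $(X_0,t_0)$, and if $f\geq0$ is smooth with compact support, then for $t_1<t_0$
\begin{equation}\label{E:mv}
f(X_0,t_0)\leq\int f\varrho\,d\mu_{t_1}+\int_{t_1}^{t_0}\!\!\int(\partial_tf-\tr_S\nabla^2f)\varrho\,d\mu_t\,dt.
\end{equation}
In particular, when flows converge, limits of support points lie in the space-time support of the limit.
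\item Let an integral $2$-varifold with weight $\mu$ have $X\in\spt\mu$ and $\int_{\bB_r(X)}|H|^2d\mu$ sufficiently small. Then \cite[Appendix A]{KS04}, \cite[\S7]{All72}, for Lipschitz $\varphi$ supported in $\bB_r(X)$,
\begin{equation}\label{E:sob}
\mu(\bB_r(X))\geq cr^2,\qquad \|\varphi\|_{L^2(\mu)}\leq C\|\nabla^S\varphi\|_{L^1(\mu)}.
\end{equation}
\end{itemize}

\subsection{Smooth Graphs}
We call $g(x,t)$ \emph{exact} if its graphs $M_t$ move by mean curvature, that is, if $\partial_tg=\gamma^{ij}D_{ij}g$ with $\gamma=1+Dg^{\mathsf T}Dg$. Fix $m=12$, and let $\|\cdot\|_*$ be the parabolic H\"older norm of order $40+\frac12$. For small $\delta_0$, linear parabolic theory \cite{LSU68} and the contraction principle give the following, for graphs with $|Dg|\leq2\delta_0$ and for every $l$.
\begin{enumerate}
\item[(P1)] If $g$ is exact on $P_1$, then $\|Dg\|_{C^l}\leq C_l\delta_0$ in the interior.
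\item[(P2)] A distributional solution $w$ of a linear parabolic system with smooth coefficients and scalar principal part obeys $\|w\|_{C^l}\leq C_l\sup\{\langle w,\xi\rangle:\|\xi\|_{C^m}\leq1\}$ in the interior. This applies to the difference of two exact graphs.
\item[(P3)] Suppose $g$ has bounded derivatives and solves the system up to an error of size $C_l\eps$ in each $C^l$, with $\eps$ small. Then in the interior some exact graph is within $C_l'\eps$ of $g$ in each $C^l$.
\item[(P4)] The Cauchy problem on $\R^2$ is solvable for unit time for small data in $C^{40,1/2}$, and the solution in $\|\cdot\|_*$ depends on the data in a Lipschitz manner.
\end{enumerate}

\subsection{Excess Quantities}
Let $M$ be the graph of $g$ over $B_1$, with $|Dg|\leq2\delta_0$ and bounded derivatives. For $X$ near $M$, let $p$ be the nearest point of $M$ and let $\nu=X-p$. Let $T$, $\bH$, $\mathrm{II}$ be the tangent plane, mean curvature and second fundamental form at $p$. Put
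\[
\be=\tfrac12|S-T|^2=\tr(T^\perp S),\qquad \bd=(\be+|\nu|^2)^{1/2},\qquad W=H-\bH,
\]
\[
\omega=\det(1-\mathrm{II}_\nu)^{-1}=1+\bH\cdot\nu+O(|\nu|^2).
\]
We have $Dp=(1-\mathrm{II}_\nu)^{-1}T$. So the Jacobian of $p$ on $S$ is $\omega J$, where $J$ is the Jacobian of $T$ on $S$, and $0\leq1-\frac12\be-J\leq C\be^2$. For an integral varifold $V$ with weight $\mu$, the area formula gives $p_\#(\omega J\mu)=N\Hh^2$ on $M$, with $N$ integer-valued. The \emph{signed excess} is the measure on $M$ given by
\begin{equation}\label{E:sigma}
\sigma=p_\#\big(\omega(1-\tfrac12\be)\mu\big)-Q\Hh^2=(N-Q)\Hh^2+p_\#\big(O(\be^2)\mu\big).
\end{equation}
For a flow, a family of graphs $M_t$ and an integrand $G(X,S,t)$, put
\[
I_t(G)=\int G\,dV_t-Q\int_{M_t}G(X,T_XM_t,t)\,d\Hh^2,\qquad I(G)=\int I_t(G)\,dt.
\]
If $G$ does not depend on $S$, then $I_t(G)$ is defined for every $t$.

\begin{defn}
A slice in $C_1$ is \emph{$\eta$-flat over $g$} if
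\begin{enumerate}
\item[(F1)] $|z-g(x)|\leq\eta$ on its support;
\item[(F2)] $|I_t(\psi)|\leq\eps_0\|\psi\|_{C^3}$ for all test functions $\psi(X)$.
\end{enumerate}
The flow is \emph{$\eta$-flat on $P_1$ over $g$} if $g$ is exact, $|Dg|\leq\delta_0$, and (F1), (F2) hold for all $|t|<1$. Flatness on other cylinders is defined by translation and parabolic scaling.
\end{defn}
The constant $\eps_0$ is fixed in Lemma \ref{lem:count}, and $\eta$ is always assumed small. Replacing $g$ by $g'$ changes the constant in (F2) by at most $C\|g-g'\|_{C^1}$.

\part{A Signed Excess Estimate for Time Slices}\label{part:slice}

In this part $V$ is an integral $2$-varifold in $C_1$ with $H\in L^2(\mu)$ and area ratios at most $\Lambda$. It is $\eta$-flat over a graph $M$ with $|Dg|\leq2\delta_0$ and $\|D^2g\|_{C^8}\leq\delta\leq C$. We write
\[
E=\eta^2+\int|W|^2d\mu,\qquad L=\log(1/\eta).
\]

\section{The Projected Multiplicity}

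Our aim in this part is the following theorem.

\begin{theorem}[Signed Excess]\label{thm:signed}
Fix $K\geq1$, and let $\eta$ be small depending on $K$. Suppose $\phi:M\to[0,1]$ is $1$-Lipschitz and supported over $B_{1/2}$. Then
\[
\int\phi\,d\sigma\leq C(\delta+L^{-K})E.
\]
\end{theorem}

Put $u=z-g(x)$, so that $\bd$ is comparable to $|u|+|\nabla^Su|$. The Laplacian $\Delta_Vu=\tr_S\nabla^2u+Du\,H$ is smooth in $(X,S)$, is affine in $H$, and vanishes at $(p,T,\bH)$. Hence $|\Delta_Vu|\leq C(|W|+\bd)$. Testing against $\chi^2u$, for a cutoff $\chi$, gives in the interior
\begin{equation}\label{E:cacc}
\int_{C_r(x)}\bd^2\,d\mu\leq C\eta^2+C\eta r\sqrt E\qquad(r\geq\eta).
\end{equation}

Identify $M$ with $B_1$ through $\pi$, and put $\varpi=\pi\circ p$. The Jacobian of $\varpi$ on $S$ is $J_\varpi=(\det\gamma)^{-1/2}+O(\bd)$. For smooth $F$ define $v_F$ by $v_F\,dx=\varpi_\#(FJ_\varpi\mu)$, so that $v_1=N$.

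Given a vector field $Y$ on $B_1$, take the tangent field on $M$ with components $(\det\gamma)^{-1/2}Y$, and let $\widetilde Y$ be its composition with $p$. Then $\dv_S\widetilde Y=J_\varpi\dv Y+O(\bd(|DY|+|Y|))$. Since $H\perp S$, we also have $|H\cdot\widetilde Y|\leq C|H|\bd|Y|$. The first variation formula for $F\widetilde Y$ therefore gives
\begin{equation}\label{E:hor}
\begin{gathered}
Dv_F=\dv A+b,\qquad |A|\leq C\varpi_\#(|F|\bd\mu),\\
|b|\leq C\varpi_\#\big((|\nabla^SF|+|F|(1+|H|)\bd)\mu\big).
\end{gathered}
\end{equation}

Let $\rho_\ell$ be a radial mollifier supported in $B_\ell$ and at least $c\ell^{-2}$ on $B_{\ell/2}$. The next two lemmas are versions of Allard's constancy lemma \cite{All86}; compare \cite[Lemma 2.5]{OAI26a}.

\begin{lemma}\label{lem:cz}
If $v\in L^1$ and $Dv=\dv A+b$ in $B_{r+\ell}$, then for $\lambda>0$
\[
|\{x\in B_r:|v-v*\rho_\ell|>\lambda\}|\leq C\lambda^{-1}(|A|+\ell|b|)(B_{r+\ell}).
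\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be the radial function supported in $\overline B_\ell$ whose Laplacian is the Dirac mass minus $\rho_\ell$. Then $v-v*\rho_\ell=D^2\Gamma*A+D\Gamma*b$. The kernel $D^2\Gamma$ is of Calder\'on--Zygmund type, and $\|D\Gamma\|_{L^1}\leq C\ell$. Apply the weak $L^1$ estimate, after mollifying $v$, $A$ and $b$.
\end{proof}

\begin{lemma}\label{lem:count}
If $\eps_0$ is small, the following hold in the interior.
\begin{enumerate}
\item[(a)] If $E\geq\eta^{1/2}$, then $\sigma$ has total variation at most $C\eta^{1/2}E$.
\item[(b)] If $E\leq\eta^{1/2}$, then $|\sigma|(Z)\leq C\int_{\varpi^{-1}(Z^*)}\be^2d\mu$ for every Borel set $Z$. Here $Z^*$ is the $C_1\eta$-neighbourhood of $Z$, for a constant $C_1\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\eps_1$ small, then $r_0$ small, then $\eps_0$ small. Fix $x$ and consider the radii $r=2^{-i}r_0$. Call $r$ \emph{quiet} if
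\[
\int_{\varpi^{-1}B_{2r}(x)}(1+r|H|)\bd\,d\mu\leq\eps_1r^2.
\]
If $r$ is quiet, then by \eqref{E:hor} the functions $N*\rho_r$ and $N*\rho_{r/2}$ oscillate by at most $C\eps_1$ on $B_r(x)$. By Lemma \ref{lem:cz}, both are within $C\eps_1$ of $N$ at some common point. So they are within $C\eps_1$ of the same integer throughout $B_r(x)$. For $r=r_0$ this integer is $Q$, by (F2). It remains $Q$ as long as the radii are quiet. If all radii are quiet and $x$ is a Lebesgue point of $N$, then $N(x)=Q$.

Otherwise let $r=r(x)$ be the first radius that is not quiet. The previous radius, or the area bound if $r=r_0$, gives $\int_{B_{2r}(x)}N\leq Cr^2$ and $\mu(\varpi^{-1}B_{2r}(x))\leq Cr^2$. Here we use $1\leq C(J_\varpi+\bd)$. Since $|\nu|\leq\eta$, H\"older's inequality shows that
\[
\text{either}\quad\int_{\varpi^{-1}B_{2r}(x)}\be^2d\mu\geq cr^2\qquad\text{or}\quad\int_{\varpi^{-1}B_{2r}(x)}|H|\bd\,d\mu\geq\tfrac12\eps_1r .
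\]
Apply the Besicovitch theorem to the discs $B_{2r(x)}(x)$, and use \eqref{E:sigma} and \eqref{E:cacc}. The total variation of $\sigma$ is then at most $C(1+E)\int\bd^2d\mu\leq C(1+E)\eta\sqrt E$. It is also at most $C$. The first bound gives (a) when $E\leq1/\eta$, and the second gives it when $E\geq1/\eta$.

If $E\leq\eta^{1/2}$, the second alternative is impossible, because its left side is at most $Cr(r_0+\eta^{1/4})$. The first alternative and \eqref{E:cacc} give $2r(x)\leq C_1\eta$. The same covering gives (b).
\end{proof}

By Lemma \ref{lem:count} and \eqref{E:cacc}, the total variation of $\sigma$ in the interior is at most $CE$. In proving Theorem \ref{thm:signed} we may therefore assume from now on that $E\leq\eta^{1/2}$ and $\delta\leq\delta_0$. In particular \eqref{E:sob} applies on small balls.

\section{Non-Concentration of Energy on Small Necks}

We first record a De Giorgi type estimate.

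\begin{lemma}\label{lem:dg}
Let $X_0\in\spt\mu$, and suppose $\int_{\bB_r(X_0)}|H|^2d\mu$ is small. Let $f$ be a smooth $2$-Lipschitz map with $\int_{\bB_r(X_0)}|\nabla^Sf|^2d\mu\leq\varsigma^2$, where $0<\varsigma\leq r/4$. Then
\[
\mu\big(\bB_r(X_0)\cap\{|f-f(X_0)|\leq C\varsigma\log(r/\varsigma)\}\big)\geq cr^2.
\]
\end{lemma}
\begin{proof}
Let $r_i=2^i\varsigma$, and let $m_i$ be the mass of $\bB_{r_i}(X_0)\cap\{|f-f(X_0)|<(i+1)\lambda\varsigma\}$, where $\lambda\geq2$. By \eqref{E:sob}, $m_0\geq c_0r_0^2$ for all small $c_0$. If $r_{i+1}<r$, apply \eqref{E:sob} to a cutoff between the $i$th and $(i+1)$th sets. This gives
\[
m_i^{1/2}\leq C\big(m_{i+1}/r_i+m_{i+1}^{1/2}/\lambda\big).
\]
For $c_0$ small and $\lambda$ large, $m_i\geq c_0r_i^2$ therefore implies $m_{i+1}\geq c_0r_{i+1}^2$. Iterate.
\end{proof}

Put $\ell=C_1\eta$. The region of \emph{small necks} is the set $\cS$ of those $y\in M$ over $\overline B_{1/2}$ with
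\[
\int_{\bB_{4\ell}(y)}\be\,d\mu\leq\eta^2L^{-2K-2}.
\]

\begin{prop}[Non-Concentration]\label{prop:noncon}
$|\sigma|(\cS)\leq C(\delta+L^{-K})E$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:count}(b), it suffices to bound the integral of $\be^2$ over the $3\ell$-neighbourhood of $\cS$. Rotate so that $|Dg|\leq C\delta$, and define $u=z-g(x)$ in the new coordinates. Introduce the matrices
\[
a=\nabla^Su(\nabla^Su)^{\mathsf T},\qquad b=\nabla^Su(\nabla^Sx)^{\mathsf T},\qquad q=\nabla^Su(\nabla^Sz)^{\mathsf T}=a+b\,Dg^{\mathsf T}.
\]
Since $(\nabla^Sx)^{\mathsf T}\nabla^Sx+(\nabla^Sz)^{\mathsf T}\nabla^Sz=S$, we have
\begin{equation}\label{E:q}
a-bb^{\mathsf T}=qq^{\mathsf T},\qquad \be^2\leq C|q|^2+C(\delta^2+\eta^2)\bd^2.
\end{equation}
Also $\nabla^Sx(\nabla^Sx)^{\mathsf T}=\gamma^{-1}+O(\bd)$. For $F=F(x,u)$, the first variation formula for the horizontal fields $F\gamma e_j$ thus gives
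\begin{equation}\label{E:hor2}
\Big|\int(D_xF+D_uF\,b)\,d\mu\Big|\leq C\int\big(\bd|D_xF|+\delta^2\bd|D_uF|+(1+|H|)|F|\big)\,d\mu.
\end{equation}

Let $\alpha=\eta L^{-K}$ and $\psi(v)=\alpha\sqrt{\alpha^2+|v|^2}$. The map $D\psi$ is a truncation of the identity at height $\alpha$. Precisely, $|D\psi|\leq\alpha$ and $0\leq D^2\psi\leq1$, with $D^2\psi\geq\frac13$ on $\{|v|\leq\alpha\}$.

Let $\chi$ be a cutoff equal to $1$ near $\cS$, and put $k(x,x')=\chi(x)\chi(x')\rho_{2\ell}(x-x')$. Primes denote values at a second point $X'$, and derivatives of $\psi$ are evaluated at $u-u'$. Test $\Delta_Vu$ against $\int kD\psi\,d\mu(X')$, which is bounded by $C\alpha$. Using $D_xk=-D_{x'}k+O(\rho_{2\ell})$, we get
\[
\iint\big(kD^2\psi:a-D\psi\cdot b\,D_{x'}k\big)\,d\mu\,d\mu'=O(\alpha\sqrt E).
\]
For fixed $X$, apply \eqref{E:hor2} in $X'$ to the components of $F=k\,b^{\mathsf T}D\psi$. This replaces $D\psi\cdot b\,D_{x'}k$ by $kD^2\psi:bb'^{\mathsf T}$. Since $\mu(C_{2\ell}(x))\leq C\ell^2$, Cauchy--Schwarz bounds the total error by $C(\alpha/\ell+\delta^2)E+C\alpha\sqrt E$. Hence
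\[
\iint kD^2\psi:(a-bb'^{\mathsf T})\,d\mu\,d\mu'\leq C(\delta^2+L^{-K})E.
\]
Now exchange $X$ and $X'$ and add. By \eqref{E:q},
\[
a+a'-bb'^{\mathsf T}-b'b^{\mathsf T}=(b-b')(b-b')^{\mathsf T}+qq^{\mathsf T}+q'q'^{\mathsf T}.
\]
Each term on the right is positive semi-definite, so
\[
\iint kD^2\psi:qq^{\mathsf T}\,d\mu\,d\mu'\leq C(\delta^2+L^{-K})E.
\]
If $X\in\spt\mu$ is within $3\ell$ of $\cS$, Lemma \ref{lem:dg} applies to $u$ on $\bB_\ell(X)$ with $\varsigma=C\eta L^{-K-1}$. It gives mass at least $c\ell^2$ in $\bB_\ell(X)\cap\{|u'-u|\leq\alpha\}$. So $\int kD^2\psi\,d\mu'\geq c$ at such $X$, and \eqref{E:q} completes the proof.
\end{proof}

\section{Large Necks and Proof of Theorem \ref{thm:signed}}

\begin{proof}[Proof of Theorem \ref{thm:signed}]
Let $\sigma'$ be the restriction of $\sigma^+$ to $\cS\cup\{\phi\leq\eta^{1/10}\}$, and put $\widetilde\sigma=\phi(\sigma-\sigma')$. By Proposition \ref{prop:noncon}, it suffices to show that $\widetilde\sigma(M)\leq0$. Suppose instead that $\widetilde\sigma(M)>0$.

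\textbf{Step 1:} \emph{Choosing a centre.} Take an isothermal coordinate $\zeta$ on the part of $M$ over $B_{3/4}$, with $\zeta$ and $\zeta^{-1}$ bounded in $C^2$. Put $\Gamma_r=\log\max(|\cdot|,r)$ and $\eps=\eta^3$.

The potential $\Gamma_\eps*\zeta_\#\widetilde\sigma$ is continuous and tends to $+\infty$ at infinity. It is superharmonic outside the closed $\eps$-neighbourhood of $\zeta(\spt\widetilde\sigma^+)$. So it attains its global minimum at a point $\zeta(y)$ of that neighbourhood. By the definition of $\widetilde\sigma$,
\begin{equation}\label{E:centre}
\phi(y)\geq\tfrac12\eta^{1/10},\qquad\int_{\bB_{5\ell}(y)}\be\,d\mu\geq\eta^2L^{-2K-2}.
\end{equation}
Take Euclidean coordinates centred at $y$ with $T_yM=\{z=0\}$. Compose $\zeta$ with a similarity so that $\zeta(y)=0$ and $D\zeta(y)$ is the identity. This changes $\eps$ by a bounded factor.

The mean of the potential over each circle about $0$ is at least its value at $0$. The circular means of $\Gamma_\eps$ of radius $r$ equal those of $\Gamma_r$ of radius $\eps$, and so differ from $\Gamma_r$ by at most $\eps/r$. Since $K_r:=\Gamma_r-\Gamma_\eps\geq0$ for $r\geq\eta$, we obtain
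\begin{equation}\label{E:contact}
\int K_r(\zeta)\phi\,d\sigma\geq\int K_r(\zeta)\,d\widetilde\sigma\geq-C\eta^2E\geq-C\eta^{5/2}.
\end{equation}

\textbf{Step 2:} \emph{Passing to the tangent plane.} Put $R=\eta^{99/100}$, $\be_0=|\nabla^Sz|^2$ and
\[
\sigma_0=\pi_\#\big((1-\tfrac12\be_0)\mu\big)-Q\,dx.
\]
On the support in $C_{4R}$ we have $|z|\leq2\eta$ and $|\zeta\circ p|=(1+O(R))|x|$. There also $\omega-1$, $\sqrt{\be}-\sqrt{\be_0}$ and $\phi\circ p-\phi(y)$ are $O(R)$. Moreover $\mu(C_{4R})\leq CR^2$ and $K_r\leq CL$.

The resulting errors in \eqref{E:contact} are $O(LR^3)$, and we may divide by $\phi(y)$ using \eqref{E:centre}. For an upper bound we use Lemma \ref{lem:count}(b) and \eqref{E:cacc}. Altogether, for $5\ell\leq r\leq R$,
\begin{gather}
-C\eta^{2.4}\leq\int K_r\,d\sigma_0\leq CL\eta^2,\label{E:pot}\\
c\eta^2L^{-2K-2}\leq\int_{C_r}\be_0\,d\mu\leq C\eta^2,\qquad\int_{C_r}|H|\,d\mu\leq Cr\eta^{1/4}.\label{E:window}
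\end{gather}

\textbf{Step 3:} \emph{Separating the sheets.} Write $r=\eta e^s$, with $s_*:=(\log L)^2\leq s\leq L/200$, and let a dot denote $d/ds$. Put $r_*=\eta e^{s_*}$. Fix a smooth non-increasing $\varphi$, equal to $1$ on $[0,\frac34]$ and to $0$ on $[\frac9{10},\infty)$. Put
\[
\varphi_s=\varphi(|x|/r),\qquad \cT(s)=\int\varphi_s\be_0\,d\mu .
\]

Let $Z_r\subset\R^{n-2}$ be the set of heights $z$ attained on $\spt\mu\cap\overline C_r$. An \emph{$r$-cluster} is a component of the open $\eta^2$-neighbourhood of $Z_r$. The part of $V$ in $C_r$ with height in one $r$-cluster is again a varifold with mean curvature $H$.

Apply Lemma \ref{lem:dg} with $f=z$ and $\varsigma^2=\cT(s+1)$, noting that $\log(r/\varsigma)\leq2s$ by \eqref{E:window}. Together with $\mu(C_{2r})\leq Cr^2$, it shows that $Z_r$ is covered by boundedly many balls of radius $Cs\varsigma$. Hence
\begin{equation}\label{E:diam}
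\text{each $r$-cluster has diameter at most }Cs\,\cT(s+1)^{1/2}.
\end{equation}

An $r$-cluster which meets $Z_{r/2}$ also meets $Z_{r_*}$. To see this, let $\mu'$ be the corresponding part of $\mu$, and consider $(\eta e^{s'})^{-2}\int\varphi_{s'}\,d\mu'$ for $s_*\leq s'\leq s$. At $s'=s$ it is at least $c$, by \eqref{E:sob}. The first variation formula for $\varphi_{s'}x$ bounds its derivative by $C(e^{-2s'}+\eta^{1/4})$. So it is positive at $s'=s_*$.

The number of $r$-clusters meeting $Z_{r_*}$ is non-increasing in $s$. By \eqref{E:sob} it is bounded for $s\geq s_*+1$. It is therefore constant on an interval $[\Theta,\Theta^5]$ with $s_*+1\leq\Theta\leq(\log L)^C$. The function $\cT$ is monotone and, by \eqref{E:window}, varies by a factor of at most $CL^{2K+2}$. So there is $s_1\in[\Theta+1,2\Theta]$ with
\[
\cT(s_1+2)\leq2\cT_1,\qquad\text{where }\cT_1:=\cT(s_1-1).
\]
Let $r'=\eta e^{s_1+1}$ and $r''=\eta e^{\Theta^5}$. By the last two paragraphs, the part of $Z_{r'/2}$ in any $r''$-cluster lies in a single $r'$-cluster. Choose a point in each $r''$-cluster, taking it in $Z_{r'/2}$ when possible. On $\spt\mu\cap C_{r''}$ let $w$ be $z$ minus the point chosen for its cluster. Then $w-z$ is locally constant on the support, $|w|\leq C\eta$, and by \eqref{E:diam}
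\begin{equation}\label{E:w}
|w|^2\leq C\Theta^2\cT_1\quad\text{in }C_{r'/2}.
\end{equation}

\textbf{Step 4:} \emph{Growth of the height.} Put $\mathbf n=x/|x|$ and $\mathbf r=|S^\perp\mathbf n|^2\leq\be_0$, with $\mathbf r=0$ where $x=0$. For $s_*\leq s\leq\Theta^5$ define
\[
\cR=\int\varphi_s\mathbf r\,d\mu,\qquad h=\int\dot\varphi_s\frac{|w|^2}{|x|^2}\,d\mu,\qquad F=\int\dot\varphi_s\frac{w\cdot S\mathbf n}{|x|}\,d\mu .
\]
Let $\Sigma(s)$ be the average of $\int K_\rho\,d\sigma_0$ against the probability measure $-r^{-1}\varphi'(\rho/r)\,d\rho$. Then $\dot\Sigma=\int\varphi_s\,d\sigma_0$.

Put $\eps_*=\eta^2e^{-s_*}$, which is smaller than $\eta^2$ times any fixed power of $1/L$. By \eqref{E:window}, the mean curvature terms below are $O(\eta^{2.2})$, and hence $O(\eps_*)$. By \eqref{E:pot}, $-C\eps_*\leq\Sigma\leq CL\eta^2$.

We use three variations. First,
\[
\dv_S(K_\rho x)=(2-\be_0)K_\rho-(1-\mathbf r)\mathbf 1_{\{\eps<|x|<\rho\}} .
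\]
Subtract $Q$ times the same identity for the plane, use $1-\mathbf r\geq0$, and average in $\rho$. This gives
\begin{equation}\label{E:poh}
2\Sigma+\cR\leq\dot\Sigma+\tfrac12\cT+O(\eps_*).
\end{equation}
Next, the fields $\varphi_sw$ and $\dot\varphi_s|w|^2|x|^{-2}x$ give respectively
\begin{equation}\label{E:outer}
\cT=F+O(\eps_*),\qquad \dot h=2F+O(\eta^2e^{-2s})+O(\eps_*)=2F+O(\eps_*).
\end{equation}
Since $|w\cdot S\mathbf n|=|w\cdot S^\perp\mathbf n|\leq|w|\sqrt{\mathbf r}$, we have $F^2\leq h\dot\cR$.

On $[s_1-1,s_1]$, \eqref{E:w} and \eqref{E:outer} now give $h\leq C\Theta^2\cT_1$ and $\dot\cR\geq c\cT_1\Theta^{-2}$. Taking $\lambda=c'\Theta^{-4}$ with $c'$ small, we get
\[
W_0:=\cR(s_1)-\lambda h(s_1)\geq c\cT_1\Theta^{-2}\geq\eta^2L^{-2K-3}.
\]
Let $\mathcal I(s)=\int_{s_1}^sh$. Integrating $\dot\cR\geq2\lambda F-\lambda^2h$ gives
\[
\cR\geq W_0+\lambda h-\lambda^2\mathcal I-O(L\eps_*).
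\]
Put $Y=h+4\Sigma-2\lambda\mathcal I$. By \eqref{E:poh} and \eqref{E:outer}, $\dot Y\geq8\Sigma+4\cR-2\lambda h-O(\eps_*)$. Therefore
\[
\dot Y-2\lambda Y\geq8(1-\lambda)\Sigma+4W_0-O(L\eps_*)\geq W_0 .
\]
Since $Y(s_1)\geq-C\eps_*$, it follows that $Y(\Theta^5)\geq W_0e^{c\Theta}\geq\eta^2L^{-2K-3}e^{c(\log L)^2}$. But $Y\leq h+4\Sigma\leq CL\eta^2$. This is a contradiction for large $L$.
\end{proof}

\part{Brakke Flows near a Smooth Flow}\label{part:local}

\section{General Properties of Flat Flows}

Let $g$ be exact. If $w$ is a normal field, the normal velocity minus the mean curvature of the normal graph of $\eps w$ is $\eps\cL w+O(\eps^2)$. Here $\cL$ is a linear parabolic operator with scalar principal part. Let $\cL^*$ be its formal adjoint for $d\Hh^2dt$. Let $\cE G$ be the Euler--Lagrange field of $\int_{M_t}G$, and put $\langle\bar\nu,\xi\rangle=\int\xi(p,t)\cdot\nu\,d\bm$.

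\begin{theorem}\label{thm:props}
Suppose the flow is $\eta$-flat on $P_1$ over $g$. Then in the interior:
\begin{enumerate}
\item[$(\FF1)$] \textnormal{(Height Bound.)} On the support, $|\nu|^2\leq C\int|\nu|^2d\bm$.
\item[$(\FF2)$] \textnormal{(Energy Bound.)} The measures $(\bd^2+|W|^2)\bm$, $\cD$ and $|\sigma_t|\,dt$ have mass at most $C\eta^2$.
\item[$(\FF3)$] \textnormal{(Mass Bound.)} $\int|I_t(G)|\,dt\leq C\eta\|G\|_{C^1}$, and $|I_t(\psi)|\leq C\eta\|\psi\|_{C^3}$ for every $t$. In particular, the flow is $(\eta/r)$-flat over $g$ on each interior cylinder of radius $r\geq\eta^{1/10}$, with $C\eta^{1/2}$ in place of $\eps_0$ in \textnormal{(F2)}.
\item[$(\FF4)$] \textnormal{(Linearisation.)} $|I(G)-\langle\bar\nu,\cE G\rangle|\leq C\eta^2\|G\|_{C^2}$ and $|\langle\bar\nu,\cL^*\xi\rangle|\leq C\eta^2\|\xi\|_{C^4}$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1:} \emph{Height and tilt.} We have $\partial_t|\nu|^2=-2\bH\cdot\nu$ and $\frac12\nabla^2|\nu|^2=1-Dp$. Hence
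\[
\partial_t|\nu|^2-\tr_S\nabla^2|\nu|^2=-2\be+O(|\nu|\be+|\nu|^2).
\]
Also $|\nabla^S|\nu|^2|\leq2|\nu|\sqrt\be$. For a cutoff $\chi$, the function $f=e^{-Ct}\chi^2|\nu|^2$ therefore satisfies
\begin{equation}\label{E:sub}
e^{Ct}(\partial_tf-\tr_S\nabla^2f)\leq-\tfrac12\chi^2\be+C\big(|\nabla\chi|^2+|\nabla^2\chi|+|\partial_t\chi|\big)|\nu|^2.
\end{equation}
With \eqref{E:mv} this gives $(\FF1)$. With \eqref{E:brakke} it gives $\int\bd^2d\bm\leq C\eta^2$. By \eqref{E:brakke} and the area bound, $\int|H|^2d\bm\leq C$.

\textbf{Step 2:} \emph{Expanding an integrand.} By Taylor's theorem there are a normal field $c$ and a field $B$ of maps $T\to T^\perp$ with
\[
G=\omega(1-\tfrac12\be)G(p,T)+c\cdot\nu+B:(T^\perp ST)+O(\|G\|_{C^2}\bd^2).
\]
The field $Y=B^{\mathsf T}\nu$ lies in $T$, and it satisfies
\[
\dv_SY=\dv B\cdot\nu+B:(T^\perp ST)+O(\|G\|_{C^2}\bd^2),\qquad |H\cdot Y|\leq C\|G\|_{C^2}\eta|H|\bd .
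\]
The first variation formula for $Y$ and Step 1 give
\begin{equation}\label{E:expand}
|I(G)-\langle\bar\nu,c-\dv B\rangle|\leq C\|G\|_{C^2}\Big(\eta^2+\int|\sigma_t|(\spt G)\,dt\Big).
\end{equation}
The same computation for a small smooth normal graph shows that $c-\dv B=\cE G$.

\textbf{Step 3:} \emph{The defect identity.} For a test function $\Phi(X,t)$ put
\[
G_\Phi=\partial_t\Phi-\tr_S\nabla^2\Phi+2\dv_S(\Phi\bH)+\Phi|\bH|^2.
\]
Since $-|H|^2=-|W|^2-2H\cdot\bH+|\bH|^2$, the definition of $\cD$ gives
\begin{equation}\label{E:defect}
\int\Phi\,(d\cD+|W|^2d\bm)=\iint G_\Phi\,dV_t\,dt.
\end{equation}
Now take any smooth family of surfaces, with normal velocity $\mathbf v$ and mean curvature $H$. By the transport formula, the space-time integral of $G_\Phi$ over it equals that of
\[
\Phi|W|^2-(\mathbf v-H)\cdot(\nabla\Phi-\Phi H).
\]
This vanishes for $M_t$, so the right side of \eqref{E:defect} is $I(G_\Phi)$. Linearising at $M_t$ gives
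\begin{equation}\label{E:EL}
\cE G_\Phi=-\cL^*(T^\perp\nabla\Phi-\Phi\bH).
\end{equation}

\textbf{Step 4:} \emph{Conclusion.} Take $\Phi=\omega\,\chi(p,t)$ with $\chi$ a cutoff, so that $\cE G_\Phi=0$. By Lemma \ref{lem:count} and Step 1, the mass of $|\sigma_t|\,dt$ is at most $C\eta^2+C\eta^{1/2}\int|W|^2d\bm$ in the interior. By \eqref{E:expand} and \eqref{E:defect}, so is the mass of $\cD+|W|^2\bm$. Iterating four times from $\int|W|^2d\bm\leq C$, on shrinking cylinders, gives $(\FF2)$.

The first half of $(\FF4)$ is now \eqref{E:expand}. For the second half, take $\Phi=\xi(p,t)\cdot\nu$ in \eqref{E:defect} and \eqref{E:EL}.

The first bound in $(\FF3)$ follows from $|G-\omega(1-\frac12\be)G(p,T)|\leq C\|G\|_{C^1}\bd$ and $(\FF2)$. For the second, we may assume $\psi\geq0$ by adding a multiple of a fixed cutoff. Let $\zeta$ be a cutoff in time with $\zeta(t)=1$. Apply \eqref{E:brakke} to $\zeta\psi$ before and after time $t$, and subtract the corresponding identities for the smooth flow. This gives
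\[
-\int_{t'>t}I_{t'}(G_{\zeta\psi})\,dt'\leq I_t(\psi)\leq\int_{t'<t}I_{t'}(G_{\zeta\psi})\,dt'.
\]
The first bound applies to both sides. The last assertion of $(\FF3)$ follows by scaling.
\end{proof}

\section{Centring and Excess Decay}

Write $I'$ for the functional $I$ formed with $g'$ in place of $g$.

\begin{lemma}[Centring]\label{lem:centre}
\begin{enumerate}
\item[(a)] Suppose the flow is $\eta$-flat on $P_1$ over $g$. Then there is an exact $g'$ on $P_{1/2}$ with $\|g'-g\|_{C^l}\leq C_l\eta$ for all $l$, such that
\[
|I'(G)|\leq C\eta^2\|G\|_{C^m}\quad\text{for all $G$ supported over }P_{1/2}.
\]
\item[(b)] Suppose $g,g'$ are exact on $P_1$, have slope at most $2\delta_0$, and differ by at most $1$. If $|I(G)|+|I'(G)|\leq\eps\|G\|_{C^m}$ for all $G$, then $\|g-g'\|_{C^l}\leq C_l\eps$ in the interior.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\chi$ be a cutoff equal to $1$ on $P_{3/4}$. In a normal frame, extend the coefficients of $\cL$ from a neighbourhood of $\spt\chi$ to all $(x,t)$. For a test field $\zeta$ over $P_{3/4}$, let $\xi$ solve $\cL^*\xi=\zeta$ with $\xi=0$ at $t=1$. Define a distribution $\mathsf r$ by $\langle\mathsf r,\zeta\rangle=\langle\bar\nu,\cL^*(\chi\xi)\rangle$.

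By $(\FF4)$ and Schauder estimates, $|\langle\mathsf r,\zeta\rangle|\leq C\eta^2\|\zeta\|_{C^{m-2}}$. The distribution $w=(\bar\nu-\mathsf r)/Q$ solves $\cL w=0$ over $P_{3/4}$. By (P2) it is smooth, with $\|w\|_{C^l}\leq C_l\eta$ in the interior. Its normal graph solves the flow up to an error $O(\eta^2)$, so (P3) gives an exact $g'$ within $O(\eta^2)$ of that graph. Finally, by $(\FF4)$,
\[
I'(G)=I(G)-Q\langle w,\cE G\rangle+O(\eta^2\|G\|_{C^2})=\langle\mathsf r,\cE G\rangle+O(\eta^2\|G\|_{C^2}).
\]

(b) Take $G=\xi(x,t)\cdot(z-g)\,j(S)$, where $j$ is smooth and equals the Jacobian of $\pi$ on planes of slope at most $1$. Then $I(G)-I'(G)=Q\int\xi\cdot(g'-g)\,dx\,dt$. Apply (P2).
\end{proof}

\begin{lemma}[Excess Decay]\label{lem:decay}
For each $\vartheta>0$ there is $\eps>0$ with the following property. Suppose the flow is $\eta$-flat on $P_1$ over $g$, with $\eta\leq\eps$ and $|Dg|\leq\delta_0/2$, and suppose $\bm(\{\theta\neq Q\})\leq\eps$ over $P_1$. Then it is $\vartheta\eta$-flat on $P_{1/4}$ over the graph $g'$ of Lemma \ref{lem:centre}.
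\end{lemma}
\begin{proof}
By $(\FF3)$, the flow is $C\eta$-flat on $P_{1/2}$ over $g'$. We measure all quantities from $g'$ and work over $P_{1/3}$. Let $U=v_\nu$, the sum of $\theta\nu$ over the fibre of $\varpi$. We claim that $U/\eta\to0$ in measure as $\eps\to0$.

By \eqref{E:hor}, $(\FF2)$ and Lemma \ref{lem:cz}, for small fixed $\ell$ and any $\lambda>0$,
\[
|\{(x,t):|U-U*\rho_\ell|>\lambda\eta\}|\leq C(\eta+\ell)/\lambda .
\]
Fix $x$ and put $\psi=\rho_\ell(x-\varpi)(\det\gamma)^{-1/2}\nu$, which vanishes on the graph of $g'$. The functions $U*\rho_\ell(x,t)$ and $\mu_t(\psi)$ differ by at most $C_\ell\eta^2$ in $L^1(dt)$.

By \eqref{E:defect} applied to $\zeta(t)\psi$, with $(\FF2)$ and $(\FF3)$, the function $t\mapsto\mu_t(\psi)$ has essential variation at most $C_\ell\eta$. By Lemma \ref{lem:centre}(a), its mollification at scale $h$ is at most $C_\ell h^{-m-1}\eta^2$. Hence
\[
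\int|\mu_t(\psi)|\,dt\leq C_\ell(h\eta+h^{-m-1}\eta^2).
\]
Taking $h=\eta^{1/(m+2)}$ and then $\ell$ small proves the claim.

We have $\iint|N-Q|\leq C\eta^2$. So outside a set of $(x,t)$ of measure $C(\eps+\eta^2)$, the fibre consists of one point of multiplicity $Q$, and there $U=Q\nu$. Since $|\nu|\leq C\eta$ and $1\leq C(J_\varpi+\be)$, it follows that $\int|\nu|^2d\bm=o(\eta^2)$ as $\eps\to0$. Now apply $(\FF1)$. Condition (F2) on $P_{1/4}$ follows from $(\FF3)$.
\end{proof}

\begin{corollary}\label{cor:decay}
Assume the hypotheses of Theorem \ref{thm:B}, and let $\eta_0$ be small. After a translation, rotation and rescaling which take $(X_0,t_0)$ to the origin, the flow is $\eta_0$-flat on $P_1$ over $0$. For each $r=4^{-i}$ it is $\eta(r)$-flat on $P_r$ over an exact $g^r$, where
\[
\|g^r\|_*\leq C\eta_0,\qquad\eta(r)\leq\eta_0r^{400},\qquad\eta(r)=o(r^l)\ \text{ for every }l.
\]
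\end{corollary}
\begin{proof}
For $\psi\geq0$, the function $\mu_t(\psi)-C_\psi t$ is non-increasing by \eqref{E:brakke}. So the convergence in hypothesis (i) is locally uniform in time. The supports also approach the plane. We may therefore restrict a blow-up to a neighbourhood of the plane and obtain flatness on $P_1$.

Iterate Lemma \ref{lem:decay}, using hypothesis (ii). We may take $\vartheta=4^{-400}$ at every step, and $\vartheta\to0$ as $r\to0$. The increments satisfy $\|g^{r/4}-g^r\|_*\leq Cr^{-40}\eta(r)$ on $P_{r/4}$, and are summable.
\end{proof}

\part{Unique Continuation and Conclusion}\label{part:uc}

\section{Propagation of Flatness}

We work in the setting of Corollary \ref{cor:decay}. Choose, in this order, $s_0$ large, $R_*$ small, $k_0$ large and $\eta_0$ small. Put
\[
k_{j+1}=k_j^2,\qquad R_0=R_*,\qquad R_{j+1}=R_j-7k_j^{-1/4},
\]
so that $R_j\geq R_*/2$ for all $j$. Given a graph $g_j$, let $d_j(x)$ be the intrinsic distance, in the graph of $g_j(\cdot,0)$, between the points over $0$ and over $x$.

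\begin{prop}\label{prop:prop}
There are exact graphs $g_j$ on $\R^2\times(-k_j^{-3/4},k_j^{-3/4})$, with $g_0=0$, such that:
\begin{enumerate}
\item[(a)] $\|g_{j+1}-g_j\|_*\leq\exp(-k_j^{1/6}/3)$;
\item[(b)] if $d_j(y)\leq R_j$ and $|t|\leq\frac12k_j^{-3/4}$, the flow is $\exp(-k_j^{1/6})$-flat on $P_{1/k_j}(y,t)$ over $g_j$.
\end{enumerate}
\end{prop}

\begin{proof}
For $j=0$, (b) follows from $(\FF3)$. Suppose $g_j$ has been constructed, and write $k=k_j$.

\textbf{Step 1:} \emph{A Whitney covering.} For $t<0$ put
\[
\tau=-t,\qquad s=\log\frac1{k\tau},\qquad\ell=\sqrt{\frac\tau{ks}},\qquad\eps(t)=\min\{\tau^{100},\exp(-k^{1/6}/2)\}.
\]
Let
\[
\Omega^*=\big\{(x,t):s\geq s_0,\ d_j(x)\leq\min(R_j,5\sqrt{sk\tau})\big\}.
\]
On this set $\tau\leq\ell\leq e^{-s_0/2}/k$ and $\ell^2/\tau=1/(ks)$.

Choose cylinders $P=P_{\ell(t)}(y,t)$ centred in $\Omega^*$, such that the $\frac12P$ cover $\Omega^*$ and the $200P$ have bounded overlap. Take a subordinate partition of unity $\chi_P$ with the natural scale-invariant bounds. The quantities $\tau,s,\ell,\eps$ are essentially constant on $200P$. At most $Ck^3s^3$ cylinders have $s$ in a given unit interval. By \emph{the units of $P$} we mean those in which $P$ has radius $1$.

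We claim that on $200P$ the flow is $\eps$-flat over an exact $g^0_P$ with $\|g^0_P\|_*$ small. If $\tau\geq\exp(-k^{1/6}/200)$, this follows from (b) and $(\FF3)$, with $g^0_P=g_j$. Otherwise $200P\subset P_{r/2}$ for the radius $r=4^{-i}\in[\tau^{1/3},4\tau^{1/3})$. The claim then follows from Corollary \ref{cor:decay} and $(\FF3)$, with $g^0_P=g^r$.

\textbf{Step 2:} \emph{The centre manifold.} Define
\[
\eta_P=e^{-1/\tau^2}+\inf\{\eta:\text{the flow is $\eta$-flat on $16P$ over some exact graph}\}.
\]
Then $\eta_P\leq C\eps$. By Corollary \ref{cor:decay}, $\eta_P$ tends to $0$ faster than any power of $\tau$. Let $\bar\eta_P$ be the largest $\eta_{P'}$ over those $P'$ which meet $100P$.

Apply Lemma \ref{lem:centre}(a) to a graph over which the flow is $\eta_P$-flat on $16P$, obtaining an exact $g_P$ on $8P$. Put $g=\sum\chi_Pg_P$. From now on $M_t$, $\nu$, $\sigma_t$ and $I$ refer to $g$.

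Let $100P\subset\Omega^*$. By Lemma \ref{lem:centre}(b), in the units of $P$ we have $\|g-g_P\|_{C^l(2P)}\leq C_l\bar\eta_P^2$. With Theorem \ref{thm:props}, this shows that in these units the slices over $2P$ are $C\bar\eta_P$-flat over $g$, and that over $2P$
\begin{equation}\label{E:cm}
\int(\bd^2+|W|^2)\,d\bm\leq C\bar\eta_P^2,\qquad|I(G)|\leq C\bar\eta_P^2\|G\|_{C^m}.
\end{equation}
Lemma \ref{lem:centre}(b) and $(\FF3)$ also compare $g_P$ with $g^0_P$. In the original units they give, on $2P$,
\begin{equation}\label{E:cm2}
\|g-g^0_P\|_*\leq C\tau^{-41}\eps .
\end{equation}
So $g$ has small norm $\|\cdot\|_*$ near each point, uniformly as $\tau\to0$.

In the units of $P$, the graph $g$ solves the flow on $30P$ up to an error $O(\bar\eta_P^2)$. By (P3) it is within $O(\bar\eta_P^2)$ of an exact graph on $20P$. That graph satisfies (F2), by \eqref{E:cm2} and $(\FF3)$. Applying $(\FF1)$ to it gives, in the units of $P$,
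\begin{equation}\label{E:cm3}
\eta_P^2\leq C\int_{30P}|\nu|^2d\bm+C\bar\eta_P^4+Ce^{-2/\tau^2}.
\end{equation}

\textbf{Step 3:} \emph{The weight.} Let $d$ be the intrinsic distance in $M_t$ from the point over $0$. Then $0.99\leq d/d_j\leq1.01$, and $|d-d_j|\leq C/k$ at those times for which $g^0_P=g_j$. Put $R=R_j-k^{-1/4}$ and
\[
b(d,s)=4(s-\log s)-\tfrac14d^2e^s,\qquad\beta=\max_{s\geq s_0}b(R,s)=b(R,s_R).
\]
The number $s_R$ is bounded in terms of $R_*$, and $\beta\to\infty$ as $R_*\to0$. Define
\[
a=k(b(d,s)-\beta)=4k(s-\log s)-\frac{d^2}{4\tau}-k\beta,\qquad\kappa=\frac k\tau\Big(1-\frac1s\Big).
\]
On $\Omega:=\{a>0\}$ we have $s>s_0+1$ and $d<\min(R,4\sqrt{sk\tau})$. Hence $1000P\subset\Omega^*$ whenever $P$ meets $\Omega$.

Let $a_P$ be the value of $a$ at the centre of such a $P$. In the units of $P$, the functions $a-a_P$ and $\kappa$ have bounded derivatives up to order $m+2$ near $P$. In these units $M_t$ is within $C\ell$ of a static plane in $C^{20}$.

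In the original units, $|\nabla d|=1$, $\nabla^2(d^2/2)=T+O(d^2)$ and $\partial_td^2=O(d)$, and the higher derivatives of $d^2$ are bounded. Also $d\leq C\tau/\ell$. So, in the units of $P$,
\begin{equation}\label{E:a}
|\nabla a|^2=\frac{d^2}{4\tau^2},\qquad\nabla^2a=-\frac T{2\tau}+O(\ell),\qquad\partial_ta=4\kappa-\frac{d^2}{4\tau^2}+O(\ell).
\end{equation}
Here and in Step 4, $O(\ell)$ denotes a term whose $C^m$ norm in the units of $P$ is at most $C\ell$.

\textbf{Step 4:} \emph{The Carleman estimate.} Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. For large $s_1$ put
\[
\chi=\zeta(a)\zeta(s_1-s),\qquad\Psi=a\circ p+\log\omega-\kappa|\nu|^2,\qquad\Phi=(\chi\circ p)e^\Psi .
\]
Since $H\perp S$, we have $-|H|^2\leq-2H\cdot\nabla\Psi+|S^\perp\nabla\Psi|^2$. So \eqref{E:brakke} gives $\iint G\,dV_t\,dt\geq0$, where
\[
G=\partial_t\Phi-\tr_S\nabla^2\Phi+2\dv_S(\Phi\nabla\Psi)+\Phi|S^\perp\nabla\Psi|^2 .
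\]
On $M_t$ we have $T^\perp\nabla\Psi=\bH$ and $T^\perp\nabla\Phi=\Phi\bH$. Therefore
\[
\int_{M_t}G=\int_{M_t}\partial_t\Phi=\frac d{dt}\int_{M_t}\Phi,
\]
whatever the velocity of $M_t$. Thus $I(G)\geq0$.

We split $G$ using the functions $\chi_P\circ\varpi$. Suppose first that $\chi=1$ on $P$. There $G=e^\Psi(\partial_t\Psi+|\nabla\Psi|^2+\tr_S\nabla^2\Psi)$. In the units of $P$, each term containing the curvature or the velocity of $M_t$ is $O(\ell)$. By \eqref{E:a} and $\tr(ST)=2-\be$,
\[
\partial_t\Psi+|\nabla\Psi|^2+\tr_S\nabla^2\Psi=\Big(4\kappa-\frac1\tau\Big)\Big(1-\frac\be2\Big)+(4\kappa^2-\kappa')|\nu|^2+O(\ell),
\]
where $\kappa'=d\kappa/dt$. Expanding $e^{-\kappa|\nu|^2}$, we find
\begin{equation}\label{E:G}
G=e^{a}\omega\Big[\Big(4\kappa-\frac1\tau\Big)\Big(1-\frac\be2\Big)-\Big(\kappa'-\frac\kappa\tau\Big)|\nu|^2\Big]+e^{a_P}\big(O(\ell)+G_2\big),
\end{equation}
with $|G_2|\leq C|\nu|^2\bd^2$.

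The first term in the bracket contributes the integral of a non-negative function against $\sigma_t\,dt$. We bound it by Theorem \ref{thm:signed}, with $K=11$, $\delta=C\ell$ and $\eta=C\bar\eta_P$. Here $L\geq c\max(s,k^{1/6})$, by the definition of $\eps$. The last term of \eqref{E:G} is bounded by \eqref{E:cm}. In the original units, these two contributions together are at most
\[
C(\ell+L^{-11})\,\ell^2e^{a_P}\bar\eta_P^2 .
\]
The remaining term has the good sign. Its coefficient is $\kappa'-\kappa/\tau=k/(s\tau)^2$, which equals $1/(ks^4)$ in the units of $P$. We therefore set $w_P=\ell^2e^{a_P}/(ks^4)$, and note that
\[
ks^4(\ell+L^{-11})\leq s^{7/2}e^{-s/2}+Ck^{-1/6}\leq\eps_2,
\]
where $\eps_2$ is as small as we wish, by the choice of $s_0$ and $k_0$.

If $\chi$ is not identically $1$ on $P$, then \eqref{E:cm} bounds the contribution of $P$ by $C\ell^2e^{a_P}\bar\eta_P^2$. Where the factor $\zeta(a)$ is not $1$ we have $a_P\leq C$, and the sum of these terms is at most $C\sum\ell^2\eps^2\leq C$. Where the factor $\zeta(s_1-s)$ is not $1$, the sum tends to $0$ as $s_1\to\infty$. This is because $e^a\leq e^{4ks}$, while $\eta_P$ decays faster than any power of $\tau$.

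Let $\mathcal W$ be the set of cylinders with $a>1$ on $100P$, and put
\[
\mathcal Y=\sum_{P\in\mathcal W}w_P\eta_P^2 .
\]
The same decay shows that $\mathcal Y$ is finite. Weights of neighbouring cylinders are comparable, and $a_P\leq C$ if a neighbour of $P$ lies outside $\mathcal W$. So the sum of $w_P\bar\eta_P^2$ over the cylinders meeting $\Omega$ is at most $C\mathcal Y+C$.

Letting $s_1\to\infty$ in $I(G)\geq0$, we obtain
\[
\sum_{P\in\mathcal W}w_P\int_{30P}|\nu|^2d\bm\leq C\eps_2\mathcal Y+C,
\]
where each integral is in the units of $P$. By \eqref{E:cm3}, $\mathcal Y\leq C(\eps_2+\sup\eta_P^2)\mathcal Y+C$. Hence $\mathcal Y\leq C$.

\textbf{Step 5:} \emph{Restarting the smooth flow.} Let $t_*=-e^{-s_R}/k$. At this time $a=\frac14ke^{s_R}(R^2-d^2)$. This is at least $ck^{3/4}$ on, and within $k^{-1/2}$ of, the set $\{d_j\leq R-2k^{-1/4}\}$. Since $\mathcal Y\leq C$, over that set $\spt\mu_{t_*}$ lies within $\exp(-k^{2/3})$ of the graph of $g(\cdot,t_*)$.

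Let $\chi'$ be a cutoff at scale $k^{-1/4}$, supported in that set and equal to $1$ on $\{d_j\leq R-3k^{-1/4}\}$. Let $g_{j+1}$ be the exact graph on $\R^2\times[t_*,-t_*]$ with initial data $g_j+\chi'(g-g_j)$ at time $t_*$. By \eqref{E:cm2} and (P4), it satisfies (a). In particular $|d_{j+1}-d_j|\leq1/k$ on $B_1$.

Let $X_0=(x_0,z_0)\in\spt\mu_{t_0}$, with $t_*<t_0\leq-t_*$ and $d_j(x_0)\leq R-4k^{-1/4}$. Apply \eqref{E:mv} from time $t_*$, together with \eqref{E:sub} for $g_{j+1}$. Use a time-independent cutoff at scale $k^{-1/4}$ about $x_0$. Since $|t_*|\leq1/k$, the heat kernel is at most $k^C\exp(-ck^{1/2})$ wherever this cutoff varies. Hence
\[
|z_0-g_{j+1}(x_0,t_0)|^2\leq C\exp(-2k^{2/3})+k^C\exp(-ck^{1/2}).
\]
We have $k_{j+1}^{1/6}=k^{1/3}$ and $k_{j+1}^{-3/4}\leq|t_*|$. So this gives (F1) on the cylinders required in (b) for $j+1$. Condition (F2) on them follows from (b) for $j$, from $(\FF3)$ and from (a), because rescaling costs only a power of $k$. This completes the induction.
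\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Corollary \ref{cor:decay} and Proposition \ref{prop:prop}. By Proposition \ref{prop:prop}(a), and by (P1) and (P2) at scale $1/k_{j+1}$, for every $l$
\[
\|(g_{j+1}-g_j)(\cdot,0)\|_{C^l}\leq C_lk_{j+1}^l\exp(-k_j^{1/6}/3).
\]
So $g_j(\cdot,0)$ converges smoothly to a smooth function $g_\infty$.

Let $\psi$ be a test function supported over $B_{R_*/4}$. Proposition \ref{prop:prop}(b), $(\FF3)$ and a partition of unity at scale $1/k_j$ give
\[
\Big|\mu_0(\psi)-Q\int_{\operatorname{graph}g_j(\cdot,0)}\psi\,d\Hh^2\Big|\leq k_j^C\exp(-k_j^{1/6})\|\psi\|_{C^3}.
\]
Letting $j\to\infty$ shows that, near the origin, $\mu_0$ is $Q$ times the area measure of the graph of $g_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The Besicovitch covering theorem holds for the cylinders $\mathbf P_r=\bB_r(X_0)\times(t_0-r^2,t_0+r^2)$ \cite{Ito18}, and $\bm(\mathbf P_r)\leq Cr^4$. So at $\bm$-almost every $(X_0,t_0)$ the following hold, with $Q=\theta(X_0,t_0)$:
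\begin{itemize}
\item $\mu_{t_0}$ has an approximate tangent plane of multiplicity $Q$ at $X_0$;
\item $\bm(\mathbf P_r\cap\{\theta\neq Q\})=o(r^4)$;
\item $(|H|^2\bm+\cD)(\mathbf P_r)=O(r^4)$.
\end{itemize}
By \eqref{E:brakke} and the definition of $\cD$, for $\psi\geq0$ we have
\[
|\mu_t(\psi)-\mu_{t_0}(\psi)|\leq\int(\psi|H|^2+|\nabla\psi||H|)\,d\bm+\int\psi\,d\cD,
\]
with the integrals taken over the closed time interval between $t$ and $t_0$. For the blow-up at scale $r$, the right side is $O(r)$. So hypothesis (i) of Theorem \ref{thm:B} holds, as was also shown in \cite{LW26}.

By Theorem \ref{thm:B} and Fubini's theorem, for almost every $t$ the relatively closed set $\cS_t$ of points where the conclusion fails satisfies $\mu_t(\cS_t)=0$. For almost every $t$ we also have $H\in L^2_{\rm loc}(\mu_t)$. Then \eqref{E:sob} gives a uniform positive lower density at every point of $\spt\mu_t$, and hence $\Hh^2(\cS_t)=0$.
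\end{proof}

\begin{thebibliography}{OAI26b}
\bibitem[All72]{All72} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[All86]{All86} W.~K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).
\bibitem[Alm00]{Alm00} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem[BK23]{BK23} R.~Bamler and B.~Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem[BMW25]{BMW25} S.~Becker-Kahn, P.~Minter and N.~Wickramasekera, \emph{On the nature of stationary integral varifolds near multiplicity 2 planes}, arXiv preprint, July 2025.
\bibitem[Bra78]{Bra78} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
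\bibitem[BDF25]{BDF25} C.~Brena, C.~De Lellis and F.~Franceschini, \emph{$C^\infty$ rectifiability of stationary varifolds}, arXiv:2503.00649.
\bibitem[DS16]{DS16} C.~De Lellis and E.~Spadaro, \emph{Regularity of area minimizing currents II: center manifold}, Ann. of Math. 183 (2016).
\bibitem[Eck04]{Eck04} K.~Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
\bibitem[EF03]{EF03} L.~Escauriaza and F.~J. Fern\'andez, \emph{Unique continuation for parabolic operators}, Ark. Mat. 41 (2003).
\bibitem[Hui90]{Hui90} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem[Ilm95]{Ilm95} T.~Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint, 1995; arXiv:2601.21133.
\bibitem[Ito18]{Ito18} T.~Itoh, \emph{The Besicovitch covering theorem for parabolic balls in Euclidean space}, Hiroshima Math. J. 48 (2018).
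\bibitem[KT14]{KT14} K.~Kasai and Y.~Tonegawa, \emph{A general regularity theory for weak mean curvature flow}, Calc. Var. Partial Differential Equations 50 (2014).
\bibitem[KT17]{KT17} L.~Kim and Y.~Tonegawa, \emph{On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier 67 (2017).
\bibitem[KT20]{KT20} L.~Kim and Y.~Tonegawa, \emph{Existence and regularity theorems of one-dimensional Brakke flows}, arXiv:2004.09763.
\bibitem[KS04]{KS04} E.~Kuwert and R.~Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. 160 (2004).
\bibitem[LSU68]{LSU68} O.~A. Ladyzhenskaya, V.~A. Solonnikov and N.~N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.
\bibitem[LW26]{LW26} Y.~T. Liu and M.~Workman, \emph{Parabolic rectifiability of the Brakke flow}, arXiv:2606.22441.
\bibitem[Men13]{Men13} U.~Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. 23 (2013).
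\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Almost-everywhere regularity of stationary integral varifolds}, preprint, September 2026, github.com/openai/math.
\bibitem[OAI26b]{OAI26b} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint, October 2026, github.com/openai/math.
\bibitem[Poo96]{Poo96} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).
\bibitem[Ton03]{Ton03} Y.~Tonegawa, \emph{Integrality of varifolds in the singular limit of reaction-diffusion equations}, Hiroshima Math. J. 33 (2003).
\bibitem[Ton14]{Ton14} Y.~Tonegawa, \emph{A second derivative H\"older estimate for weak mean curvature flow}, Adv. Calc. Var. 7 (2014).
\end{thebibliography}

\end{document}
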